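\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Ptf}{\Phi^{\rm TF}}
\newcommand{\rtf}{\rho^{\rm TF}}
\newcommand{\Ftf}{F^{\rm TF}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\one}{\mathbf 1}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\HH}{\mathbb H}
\newcommand{\wick}[1]{[\![#1]\!]}
\newcommand{\la}{\lessapprox}

\title[The failure of the Aufbau principle]{The failure of the Aufbau principle in large atoms for every ordering of the subshells}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Aufbau principle says that the subshells of neutral atoms are filled one at a time in a fixed order. Madelung's order is known to be wrong for large atoms. We prove, in the full non-relativistic many-body theory, that every other order is wrong as well. For any order, at least $X(\log X)^{-B}$ atomic numbers $Z\in[X,2X]$ have angular momentum occupation numbers that miss the prediction by $Z^{1/3}(\log Z)^{-B}$ or more. Up to the logarithm, this is a whole subshell. The reason is that a subshell of nearly circular orbits cannot be filled by itself.
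\end{abstract}

\maketitle

\section{Introduction}

Chemistry builds up the periodic table by the Aufbau principle. This principle makes two claims. The subshells of neutral atoms are filled one after another in a fixed order, and that order is given by Madelung's rule. Bjerg, Fournais, Hearnshaw and Solovej \cite{BFHS} disproved the second claim for large atoms. This leaves open whether a better order, such as the one suggested by Fermi's model, can rescue the principle. We show that none can: the first claim is false too.

We work in the setting of \cite{BFHS}. In units with $\hbar=2m=e=1$, let
\[
H_{Z,N}=\sum_{i=1}^N\Big(-\Delta_i-\frac Z{|x_i|}\Big)+\sum_{i<j}\frac1{|x_i-x_j|}
\]
act on $\bigwedge^NL^2(\mathbb R^3,\mathbb C^2)$, and let $E(Z,N)$ be the bottom of its spectrum. For each integer $Z$ we fix an arbitrary normalized ground state $\Psi_Z$ of $H_{Z,Z}$, with one-particle density matrix $\gamma_{\Psi_Z}$. If $P_\ell$ is the projection onto angular momentum $\ell$, the occupation numbers are
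\[
N_\ell(Z)=\Tr[P_\ell\gamma_{\Psi_Z}].
\]
A subshell of angular momentum $\ell$ has room for $g_\ell=2(2\ell+1)$ electrons.

The Thomas-Fermi density and potential are related by
\[
\Ptf_Z=Z|x|^{-1}-\rtf_Z*|x|^{-1}=(3\pi^2\rtf_Z)^{2/3}.
\]
We omit the subscript when $Z=1$. Fermi's function
\[
\kappa(\lambda)=\frac1\pi\int_0^\infty\big(\Ptf(r)-\lambda^2r^{-2}\big)_+^{1/2}dr
\]
is positive for $\lambda<\lambda_c$ and zero beyond, where $\lambda_c^2=\max r^2\Ptf(r)$. The value $\lambda_c$ is the angular momentum of the circular orbit of zero energy. The main theorem of \cite{BFHS}, with Fatou's lemma and $\int4\lambda\kappa=1$, gives
\begin{equation}\label{eq:fermi}
\frac1Z\sum_{\lambda_1\le\ell Z^{-1/3}\le\lambda_2}N_\ell(Z)\longrightarrow\int_{\lambda_1}^{\lambda_2}4\lambda\kappa(\lambda)\,d\lambda
\end{equation}
as $Z\to\infty$, uniformly in $\lambda_1,\lambda_2$. This excludes Madelung's order. It says nothing about individual subshells, which hold only $O(Z^{1/3})$ electrons.

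Orders of filling have mostly been studied for independent electrons in the Thomas-Fermi potential, from Fermi \cite{Fermi} and Latter \cite{Latter} to the periodicity theorem of Bjerg and Solovej \cite{BS}. Such models leave out the effect of a subshell on the field while it is being filled. Khodel, Clark, Li and Zverev \cite{KCLZ} argued on physical grounds that this effect can lock two levels together in a finite Fermi system. Fractional occupations are also seen in density functional computations for atoms \cite{KMK}. We know of no earlier theorem of this kind for the many-body atom.

By a \emph{filling rule} we mean any sequence $\ell_1,\ell_2,\dots$ of non-negative integers, listing the angular momenta of the subshells in their order of filling. Madelung's rule is $0,0,1,0,1,0,2,1,0,\dots$. With $Z_i=g_{\ell_1}+\dots+g_{\ell_i}$, a rule predicts
\[
N^{\rm rule}_\ell(Z)=g_\ell\,\#\{j<i:\ell_j=\ell\}+(Z-Z_{i-1})\,\delta_{\ell,\ell_i}
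\qquad(Z_{i-1}\le Z\le Z_i).
\]
Our main result is that all of these predictions fail.

\begin{thm}\label{thm:main}
There are constants $B$ and $X_0$ with the following property. For every filling rule, every choice of ground states and every $X\ge X_0$, at least $X(\log X)^{-B}$ integers $Z\in[X,2X]$ satisfy
\[
\sum_{\ell=0}^\infty\big|N_\ell(Z)-N_\ell^{\rm rule}(Z)\big|\ge\frac{Z^{1/3}}{(\log Z)^{B}}.
\]
\end{thm}

It follows from a statement about two atoms: their configurations cannot be closed and differ by just one nearly circular subshell.

\begin{thm}\label{thm:two}
There are constants $c_0,B>0$ such that the following holds for all large $Z$. For all integers $\hat Z\ge1$, $n_0,n_1,\dots$ and $\ell_*$ with $|\ell_*Z^{-1/3}-\lambda_c|\le c_0$,
\begin{equation}\label{eq:two}
\sum_\ell\big|N_\ell(Z)-g_\ell n_\ell\big|+\sum_\ell\big|N_\ell(\hat Z)-g_\ell(n_\ell+\delta_{\ell,\ell_*})\big|>\frac{Z^{1/3}}{(\log Z)^B}.
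\end{equation}
\end{thm}

The mechanism is as follows. After a dilation, adding a proton and an electron in a circular orbit amounts to moving one unit of charge from the whole cloud onto a sphere. The closed subshells screen this change. The screened equation obeys a maximum principle, which shows that the level of the subshell rises, by order $Z^{2/3}$ over a complete filling. But the Fermi level of a neutral atom is $O(1)$. The subshell would thus have to lie above the Fermi level when empty, below it when full, and rise in between.

To make this rigorous we must control the true ground state to within $o(Z^{2/3})$ per electron in the subshell. Our tool is a bound on the fluctuations of the electric potential, Lemma~\ref{lm:R}. It builds on the localization used by Bach \cite{Bach} and by Graf and Solovej \cite{GS}, and on the control of particle-hole pairs by kinetic energy developed for gases on a torus \cite{HPR,CHN}. We also rely on Ivrii's estimate of the density \cite{Ivrii} and on a priori bounds from the recent preprints \cite{OAI1,OAI2} on the ionization conjecture. These inputs are stated in Section~\ref{sec:mb}.

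We do not know whether the logarithms can be removed. Our method also leaves open whether the outermost electrons behave periodically in $Z^{1/3}$, as they do in the model of \cite{BS}.

Throughout, $Z$ is large and $L=\log Z$. We write $s\lesssim t$ for $s\le Ct$, $s\asymp t$ for $s\lesssim t\lesssim s$, and $s\la t$ for $s\le CL^Ct$, with universal constants. For operators, $\|\cdot\|_2$ is the Hilbert-Schmidt norm.

\section{Thomas-Fermi potential}

This section treats the semiclassical form that describes screening by closed subshells. Put $r=e^t$ and $\Ftf(t)=r^2\Ptf(r)$, and denote $t$-derivatives by dots. Recall that $r\Ptf\to1$ as $r\to0$, and that $r^4\Ptf$ increases to a finite limit; the monotonicity expresses that $\Ptf_Z$ increases with $Z$ \cite{Lieb}. The Thomas-Fermi equation reads
\[
\ddot F^{\rm TF}-3\dot F^{\rm TF}=\Big(\frac4{3\pi}(r^4\Ptf)^{1/2}-2\Big)\Ftf .
\]
If the bracket were non-negative at a critical point, $\Ftf$ could never decrease afterwards. Hence $\Ftf$ has a single critical point $t_c=\log r_c$, a non-degenerate maximum. All derivatives of $\Ftf$ are $O(\Ftf)$, and
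\begin{equation}\label{eq:F}
\Ftf\asymp\min(r,r^{-2}),\qquad|\dot F^{\rm TF}|\asymp\Ftf\min(1,|t-t_c|).
\end{equation}

For $0<\lambda<\lambda_c$ the function $V_\lambda=\Ptf-\lambda^2r^{-2}$ is positive on an interval $(r_-,r_+)$. Let $\bar u_\lambda$ be the mean of a radial function $u$ over this interval with weight $V_\lambda^{-1/2}$. Define
\begin{align*}
\cJ(u,v)&=\frac2\pi\int_0^{\lambda_c}\lambda\,d\lambda\int_{r_-}^{r_+}(u-\bar u_\lambda)(v-\bar v_\lambda)V_\lambda^{-1/2}dr,\\
\cD(u,v)&=\int_0^\infty u'v'r^2dr+\cJ(u,v).
\end{align*}
Writing a covariance as a double integral, we get
\begin{equation}\label{eq:jump}
\cJ(u,v)=\frac12\iint\big(u(r)-u(s)\big)\big(v(r)-v(s)\big)\,dj(r,s),
\end{equation}
where $j\ge0$ is symmetric with marginal $\frac2\pi r^2(\Ptf)^{1/2}dr$. Let $\cH$ be the space of real radial functions vanishing at infinity with $\|u\|_\cH^2=\int u'^2r^2dr<\infty$. Then $|u(r)|\le r^{-1/2}\|u\|_\cH$, and $\cD(u,u)\asymp\|u\|_\cH^2$ by Hardy's inequality. Let $\cH_{R_0}$ consist of the $u\in\cH$ that vanish for $r\ge R_0$.

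\begin{lm}\label{lm:max}
There is $c_1>0$ with the following property. Let $\nu$ be a probability measure on $\{|r-r_c|\le c_1\}$ and let $R_0\ge1/c_1$. Define $v\in\cH_{R_0}$ by $\cD(u,v)=\int u\,d\nu$ for all $u\in\cH_{R_0}$. Then:
\begin{enumerate}
\item[(a)] $\int v\,d\nu-\int v\rtf dx\ge c_1$.
\item[(b)] $|\int U\,d\nu-\cD(v,U)|\le\sup_{r\ge R_0}|U|$ for all $U\in\cH$.
\item[(c)] For $0<\tau<c_1$ there is a smooth $u$ supported in $[\tau,2R_0]$ with $\|u\|_{C^3}\lesssim\tau^{-3}$ and $\|u-v\|_\cH^2\lesssim\tau R_0^C$.
\end{enumerate}
\end{lm}

\begin{proof}
By \eqref{eq:jump}, $\cD(u,v)\ge\cD(u,u)$ when $u=(v-m)_+$ with a constant $m\ge0$. This maximum principle gives $0\le v\le\max_{\operatorname{supp}\nu}v$. Since $\|v\|_\cH\lesssim1$, we have $v\lesssim\min(1,r^{-1/2})$.

Suppose first that $\nu$ is the point mass at $r_c$. Then $v\le v(r_c)$ everywhere, and $v(r_c)=\max_uu(r_c)^2/\cD(u,u)\gtrsim1$. So $v\le v(r_c)/2$ outside a fixed radius. As $\rtf$ is a strictly positive probability density, the left side of (a) is bounded below by a positive constant. A general $\nu$ is within $O(c_1^{1/2})$ of the point mass in the dual of $\cH$, and $\rtf$ belongs to this dual. This proves (a) for small $c_1$.

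Let $U_0$ be the $\cD$-orthogonal projection of $U$ onto $\cH_{R_0}$. Then $\int U_0\,d\nu=\cD(v,U)$, and the maximum principle gives $|U-U_0|\le\sup_{r\ge R_0}|U|$. This is (b).

On $(0,R_0)$ we have $(r^2v')'=-\nu+O(\min(r^{3/2},1))$, and $r^2v'\to0$ at the origin. Thus $v'$ is bounded and has total variation $O(R_0^C)$. For (c), cut $v$ off near the origin and mollify it, both on the scale $\tau$.
\end{proof}

\section{Many-body formulation}\label{sec:mb}

We average $\Psi_Z$ over rotations of space and of spin. The result is a mixed ground state $\langle\cdot\rangle$ with the same occupation numbers, whose density matrix $\gamma$ and density $\rho$ are rotation invariant. We suppress spin variables and write $\|Y\|_\Psi=\langle Y^*Y\rangle^{1/2}$. Put
\[
q(r)=\int_{|x|>r}\rho,\qquad\Phi=\frac Z{|x|}-\rho*\frac1{|x|},\qquad A=-\Delta-\Phi .
\]
By Newton's theorem $\Phi'=-q/r^2$. So $\Phi$ is convex in $r$, and $0\le\Phi\le q/r$.

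We use three known estimates:
\begin{gather}
E(Z,N)\ge E(Z,Z)-C\quad\text{for all }N,\label{eq:aff}\\
q(r)\le C(1+r^{-3}),\label{eq:q}\\
\|\nabla(\Phi-\Ptf_Z)\|_{L^2}^2\le CZ^{5/3}.\label{eq:ivrii}
\end{gather}
The bound \eqref{eq:aff} is proved in \cite{OAI1}. It is also shown there that a state with energy at most $\inf_NE(Z,N)+\epsilon$ has at most $C(\max(r^{-3},1)+\sqrt{\epsilon r})$ electrons on average in $r\le|x|\le2r$. Both facts are restated in \cite[Section~2.1]{OAI2}. Together with the radius bound $q(C)\le1/2$ of \cite[Theorem~1.2]{OAI1} they give \eqref{eq:q}. (These papers use $-\Delta/2$, which changes only the constants.) For \eqref{eq:ivrii}, even with $o(Z^{5/3})$, see \cite[Section~1.4]{Ivrii}.

We also need two standard facts. The kinetic energy and the Coulomb energy of $\rho$ are $O(Z^{7/3})$. Moreover $\sup\rho\le Z^C$, by Sobolev's inequality, because the Schr\"odinger equation and Hardy's inequality give $\|\Delta_1\Psi_Z\|\le Z^C$.

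Fix a smooth radial $0\le\varphi\le1$, not identically zero, supported in the unit ball. For a ball $b=B(z,a)$ put $f_b(x)=\varphi((x-z)/a)$. By scaling, as in \cite{FL},
\[
\frac1{|x-y|}=\int f_b(x)f_b(y)\,d\mu(b),\qquad d\mu=c\,a^{-5}da\,dz .
\]
The balls with radius in $[a,2a]$ that contain a given point have measure $O(1/a)$. If $\sigma\ge0$ is radial and $a\le|z|/2$, then
\begin{equation}\label{eq:rot}
\int_b\sigma\lesssim\frac{a^2}{|z|^2}\int_{|x|\ge|z|-a}\sigma .
\end{equation}

For a self-adjoint $D$ let $K_D=\int f_bDf_b\,d\mu$, the operator with kernel $D(x,y)/|x-y|$. The form $X(D,D')=\Tr K_DD'$ is positive definite, and we write $X(D)=X(D,D)$. The exchange operator is $K=K_\gamma$. Since $\|\one_b\gamma\one_b\|\le\min(1,\Tr\one_b\gamma)$, \eqref{eq:rot} gives
\begin{equation}\label{eq:K}
K\lesssim\frac{(1+q(|x|/8))^{1/2}}{|x|},\qquad
\|\one_{\{r/4\le|x|\le4r\}}K\|\lesssim\frac{(1+q(r/8))^{1/2}}r .
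\end{equation}
Also $\|K\|\le\sup\rho*|x|^{-1}\lesssim Z^{5/3}$. Define the shifted Fock operator, its Fermi projection and the excitation energy of a density matrix $\tilde\gamma$ by
\[
H=A-K+1,\qquad P=\one(H<0),\qquad\cE(\tilde\gamma)=\Tr H(\tilde\gamma-P)\ge0 .
\]
The Cwikel-Lieb-Rozenblum bound, \eqref{eq:q} and \eqref{eq:K} give $\Tr P\lesssim Z$.

Let $\HH$ be the Hamiltonian on Fock space, and let $W(x)=\sum_j|x-x_j|^{-1}-\rho*|x|^{-1}$ be the fluctuation of the potential. The anticommutation relations give
\begin{gather}
[a(u),\HH]=a(Au)+R(u),\qquad R(u)=\int\overline{u(x)}\,W(x)a(x)\,dx,\label{eq:comm}\\
\langle\{R(u),a^*(u')\}\rangle=-\langle u,Ku'\rangle .\label{eq:anti}
\end{gather}
Removing or adding an electron in the state $u$ and using \eqref{eq:aff}, we get
\begin{equation}\label{eq:gs}
\langle a^*(u)[a(u),\HH]\rangle\le0,\qquad\langle[a(u),\HH]a^*(u)\rangle\ge-C\|a^*(u)\|_\Psi^2 .
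\end{equation}
Put $n_b=\sum_jf_b(x_j)$ and
\[
\Gamma_b=\operatorname{Var}(n_b)-\Tr\gamma f_b(1-\gamma)f_b .
\]
This quantity would vanish in a Slater determinant.

\begin{lm}\label{lm:sum}
$\cE(\gamma)+\int\Gamma_b\,d\mu\le CZ$.
\end{lm}

\begin{proof}
The sum of $\langle a^*(u)[a(u),\HH]\rangle$ over an orthonormal basis equals
\[
\Tr A\gamma+\int\langle a^*(x)W(x)a(x)\rangle\,dx=\Tr(A-K)\gamma+\int\Gamma_b\,d\mu .
\]
Choose the basis adapted to $P$. By \eqref{eq:gs}, the terms with $Pu=0$ are non-positive. By \eqref{eq:comm}--\eqref{eq:gs}, the others are at most $\langle u,(A-K)u\rangle+C$. Now use $\Tr P\lesssim Z$.
\end{proof}

We need two facts about the spectral projections of $H$. The first is an Agmon estimate.

\begin{lm}\label{lm:agmon}
Let $\Pi$ be a spectral projection of $H$ on whose range $H\le E$. Let $\chi$ be a real cutoff function with $\chi(A+1)\chi\ge(E+\tau)\chi^2$, where $\tau>0$. Then
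\[
\|\chi\Pi\|^2\lesssim\tau^{-1}\||\nabla\chi|\Pi\|^2+\tau^{-2}\|\chi K\|^2 .
\]
For radial $\chi$ the same holds within any sum of angular momentum channels. For $A$ in place of $H$ and $A+1$, it holds without the last term.
\end{lm}

\begin{proof}
For normalized $u=\Pi u$ the IMS formula gives
\[
\operatorname{Re}\langle\chi^2u,(H-E)u\rangle\ge\tau\|\chi u\|^2-\||\nabla\chi|u\|^2-\|\chi u\|\|\chi K\| .
\]
Let $u$ run through approximate eigenvectors for the top of the spectrum of $\Pi\chi^2\Pi$. The left side is then at most $o(1)$.
\end{proof}

Define the local length and the local Fermi momentum by
\[
d(z)=\max(|z|,Z^{-1}),\qquad k(z)=\min\big((Z/d)^{1/2},d^{-2}\big).
\]
For $|z|\le1$ we have $kd\ge1$, $kd^2\le1$ and $\|\one_{B(z,d/2)}K\|\lesssim k/d$. If also $|z|\ge1/Z$, then $\Phi+d|\nabla\Phi|\lesssim k^2$ on $B(z,d/2)$. By \eqref{eq:ivrii}, $\Phi\gtrsim k^2$ for $1/Z\le|x|\le2Z^{-1/4}$. Finally,
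\begin{equation}\label{eq:kint}
\int_{|z|\le1}(k^3+k^2d^{-2})\,dz\lesssim ZL .
\end{equation}

\begin{lm}\label{lm:dos}
Let $|z|\le1$.
\begin{enumerate}
\item[(a)] $\one(|H|\le\epsilon)(z,z)\lesssim\epsilon(k+\sqrt\epsilon)$ for $\epsilon\ge k/d$.
\item[(b)] $P(z,z)\lesssim k^3$.
\item[(c)] $\|\one_{B(z,a)}\one(|H|\le2k/d)\|^2\lesssim a/d$ if $|z|\le Z^{-1/4}$ and $a\le d/10$.
\end{enumerate}
\end{lm}

\begin{proof}
For $p\ge k$ we have the standard elliptic estimate
\begin{equation}\label{eq:ell}
|u(z)|^2\lesssim p^3\|u\|^2_{L^2(B(z,d/10))}+p^{-1}\|Au\|_{L^2(B(z,d/10))}^2 .
\end{equation}
It is valid near the nucleus too, where $k\asymp Z$. Let $u$ be normalized and in the range of $\one(|H|\le\epsilon)$. The $L^2$ norm of $Au$ on $B(z,d/2)$ is $O(\epsilon)$, and that of $\nabla u$ on $B(z,d/3)$ is $O(k+\sqrt\epsilon)$. For $|z|\le2/Z$, (a) follows from \eqref{eq:ell}. Otherwise we use Morawetz's identity (compare \cite{PV}):
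\begin{multline*}
\operatorname{Re}\big\langle Au,\nabla\psi\cdot\nabla u+\tfrac12(\Delta\psi)u\big\rangle\\
=\int\psi''(\nabla u,\nabla\bar u)-\tfrac14(\Delta^2\psi)|u|^2+\tfrac12(\nabla\psi\cdot\nabla\Phi)|u|^2 .
\end{multline*}
Take $\psi=(a^2+|x-z|^2)^{1/2}$ on $B(z,d/4)$, cut off inside $B(z,d/3)$. On the smaller ball $\psi''\ge a^2\psi^{-3}$ and $-\Delta^2\psi=15a^4\psi^{-7}$. Hence
\begin{equation}\label{eq:mor}
\int_{B(z,2a)}\big(a^{-1}|\nabla u|^2+a^{-3}|u|^2\big)\lesssim\epsilon(k+\sqrt\epsilon)\qquad(a\le d/10).
\end{equation}
Letting $a\to0$ proves (a).

For $a\le1/k$, (c) follows from (a). Otherwise, let $\chi$ be one on $B(z,a)$ and supported in $B(z,2a)$. By \eqref{eq:mor},
\[
k^2\|\chi u\|^2\lesssim\int\Phi|\chi u|^2\le\|\nabla(\chi u)\|^2+\|\chi u\|\|\chi Au\|\lesssim\frac{ak^2}d+\frac kd\|\chi u\| ,
\]
and (c) follows.

For (b), let $\Pi=\one(-2\epsilon\le H<-\epsilon)$ with $\epsilon\ge Ck^2$. Two applications of Lemma~\ref{lm:agmon} give $\|\one_{B(z,d/10)}\Pi\|\lesssim k/(\epsilon d)$. Then \eqref{eq:ell} with $p=\sqrt\epsilon$ gives $\Pi(z,z)\lesssim k^2d^{-2}\epsilon^{-1/2}$. Sum over dyadic $\epsilon$ and use (a) for the remaining energies.
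\end{proof}

\section{Density fluctuations}

We now bound the negative part of $\Gamma_b$ by the excitation energy. The same argument controls the exchange energy of a difference of density matrices.

\begin{lm}\label{lm:corr}
Let $0\le\tilde\gamma\le1$ be rotation invariant with trace at most $2Z$. Assume that its density is at most $Z^C$ and obeys \eqref{eq:q}, and put $\bar\gamma=(\gamma+\tilde\gamma)/2$. Then
\[
\int\max(-\Gamma_b,0)\,d\mu\le\tfrac18\cE(\gamma)+CZL^C,\qquad X(\tilde\gamma-\gamma)\le\tfrac18\cE(\bar\gamma)+CZL^C .
\]
\end{lm}

\begin{proof}
We prove both bounds at once. In the first case take $\tilde\gamma=\gamma$ and $\Xi_b=\max(-\Gamma_b,0)$. In the second put $D=\tilde\gamma-\gamma$ and $\Xi_b=\Tr f_bDf_bD$. Define
\[
\wick Y=\|(1-\bar\gamma)^{1/2}Y\bar\gamma^{1/2}\|_2,\qquad\sigma_b=\wick{f_b},\qquad M_b=\Tr\one_b\bar\gamma .
\]
In both cases
\begin{equation}\label{eq:triv}
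\Xi_b\lesssim\sigma_b^2\le M_b,\qquad\Xi_b\lesssim M_b^2 .
\end{equation}
Indeed, $\Gamma_b\ge-\sigma_b^2$ and $\Gamma_b\ge-\langle n_b\rangle^2$. In the second case $\Xi_b/4$ is the amount by which $\sigma_b^2$ exceeds the mean of the corresponding quantities for $\gamma$ and $\tilde\gamma$. We put $r_1=Z^{-2/11}$ and $a_*=Z^{-C}$ with $C$ large. All energy thresholds below are rounded up to powers of two.

\emph{Step 1: Local excitation energy.} With $\Pi_\epsilon^\pm=\one(\epsilon<\pm H\le2\epsilon)$ let
\[
\cE_b=\sum_{\epsilon\in2^{\mathbb Z}}\epsilon\Big(\|\one_b\Pi_\epsilon^+\bar\gamma^{1/2}\|_2^2+\|\one_b\Pi^-_\epsilon(1-\bar\gamma)^{1/2}\|_2^2\Big).
\]
This is the integral over $b$ of a radial function whose total integral is at most $\cE(\bar\gamma)$. If $\Pi^\pm$ is a sum of projections $\Pi^\pm_{\epsilon'}$ with $\epsilon'\ge\epsilon$, the triangle inequality gives
\begin{equation}\label{eq:tail}
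\|\one_b\Pi^+\bar\gamma^{1/2}\|_2^2+\|\one_b\Pi^-(1-\bar\gamma)^{1/2}\|_2^2\lesssim\cE_b/\epsilon .
\end{equation}
With Lemma~\ref{lm:dos} we conclude that, if $b\subset B(0,1)$ and $p\gtrsim k$ on $b$,
\begin{equation}\label{eq:Mb}
M_b\lesssim p^3a^3+p^{-2}\cE_b .
\end{equation}

\emph{Step 2: An area law.} Let $|z|\le r_1$ and $a\le d/10$. We claim that
\begin{equation}\label{eq:area}
\wick f^2\lesssim\frac{k^3a^3}{1+ka}+\frac{1+ka}{k^2}\,\cE_b
\end{equation}
for any real $f$ supported in $b$ with $|f|\le1$ and $|\nabla f|\lesssim1/a$. For $ka\le1$ this follows from \eqref{eq:Mb}. Otherwise, split the spectrum of $H$ at $\pm\epsilon$ with $\epsilon\asymp k/a$, into parts $\Pi^-$, $\Pi^0$, $\Pi^+$. By \eqref{eq:tail}, the blocks of $f$ with $\Pi^+$ on the right or $\Pi^-$ on the left contribute $O(a\cE_b/k)$ to $\wick f^2$. By Lemma~\ref{lm:dos}(a), those containing $\Pi^0$ contribute $O(k^2a^2)$. For the remaining block we use the sum rule
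\begin{align*}
\epsilon\|\Pi^+fP\|_2^2&\le\tfrac12\Tr P[f,[H,f]]\\
&\le\int|\nabla f|^2P(x,x)\,dx+\iint\frac{|f(x)-f(y)|^2}{2|x-y|}|\gamma(x,y)||P(x,y)|\,dx\,dy .
\end{align*}
The last term is $O(a^{-1}(M_b+\Tr\one_bP))$, since $\gamma\le2\bar\gamma$. Now \eqref{eq:Mb} and Lemma~\ref{lm:dos}(b) give \eqref{eq:area}.

\emph{Step 3: Small balls.} Let $|z|\le r_1$ and $a_*\le a\le d/10$, and write $f=f_b$. Put $\epsilon_j=2^j\epsilon_0$ with $\epsilon_0\asymp k/d$, and choose $J\ge1$ with $\epsilon_J\asymp k^2+a^{-2}$. Then $J\lesssim L$. Define
\begin{gather*}
\Pi_0=\one(|H|\le\epsilon_0),\qquad\Pi_{\pm J}=\one(\pm H>\epsilon_{J-1}),\\
\Pi_{\pm j}=\one(\epsilon_{j-1}<\pm H\le\epsilon_j)\quad(0<j<J).
\end{gather*}
We claim that, with $T=a^2(1+ka)$ and $\beta_b^2=L^2T\cE_b$,
\begin{equation}\label{eq:small}
\Xi_b\lesssim\sigma_b\beta_b+\beta_b^2+\|\one_b\Pi_0\one_b\|_2^2 .
\end{equation}
If $\Pi$ is a sum of $\Pi_i$ with $|i|\le j$ and $i\ne J$, Lemma~\ref{lm:dos} gives
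\begin{equation}\label{eq:low}
\|\one_b\Pi\|_2^2\lesssim T\epsilon_j .
\end{equation}
Since $T\epsilon_J\gtrsim1$, the same bound holds in operator norm even if $i=J$ is allowed.

Write $f=t+c+t^*$, where $t=\sum_{i<j}\Pi_if\Pi_j$ and $c=\sum_j\Pi_jf\Pi_j$. Group the blocks of $t$ by the index of larger modulus, giving ties to the positive index. Each group has the form $\Pi f\Pi_j$ or $\Pi_{-j}f\Pi$, with $j>0$ and $\Pi$ as in \eqref{eq:low}. In the first case
\[
d\Gamma(\Pi f\Pi_j)=\int f(x)\,a^*(\Pi\delta_x)\,a(\Pi_j\delta_x)\,dx ,
\]
so $\|d\Gamma(\Pi f\Pi_j)\|_\Psi\le\|\one_b\Pi\|_2\|\one_b\Pi_j\gamma^{1/2}\|_2\lesssim(T\cE_b)^{1/2}$ by \eqref{eq:tail} and \eqref{eq:low}. In the second case the two factors anticommute. We let $a^*(\Pi_{-j}\delta_x)$ act first and get the same bound. The same two estimates control $\wick\cdot$ for each group and for the diagonal blocks with $j\ne0$. Thus
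\begin{equation}\label{eq:blocks}
\|d\Gamma(t)\|_\Psi+\wick t\lesssim\beta_b,\qquad\wick c\lesssim\beta_b+\|\one_b\Pi_0\one_b\|_2 .
\end{equation}

Consider the first case of the lemma. Put $y=t+c$ and $Y=d\Gamma(y)-\langle n_b\rangle$, so that $n_b-\langle n_b\rangle=Y^*+d\Gamma(t)$. Since $f=y^*+t$,
\[
\|Y^*\|_\Psi^2\ge\langle[Y,Y^*]\rangle=\wick{y^*}^2-\wick y^2\ge\sigma_b^2-2\sigma_b\wick t-(\wick t+\wick c)^2 .
\]
If $\Gamma_b<0$, then $\operatorname{Var}(n_b)<\sigma_b^2$, and so
\[
\|Y^*\|_\Psi^2\le\operatorname{Var}(n_b)+2\sigma_b\|d\Gamma(t)\|_\Psi+\|d\Gamma(t)\|_\Psi^2 .
\]
These inequalities and \eqref{eq:blocks} give \eqref{eq:small}.

In the second case, $\|\one_b\Pi_jD\|_2^2\lesssim\cE_b/\epsilon_{|j|}$ for $j\ne0$ by \eqref{eq:tail}; for $j<0$ write $D=(1-\gamma)-(1-\tilde\gamma)$. Grouping blocks as before gives $\|\one_b(D-\Pi_0D\Pi_0)\one_b\|_2\lesssim\beta_b$, and \eqref{eq:small} follows again.

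\emph{Step 4: Integration.} We distinguish five classes of balls. Recall that $k\ge Z^{4/11}$ for $|z|\le r_1$.

(i) Balls with $a<a_*$ contribute $O(1)$, by \eqref{eq:triv} and the bound on the density.

(ii) Let $|z|>r_1$ and $a\le d/10$. By \eqref{eq:triv}, \eqref{eq:rot} and \eqref{eq:q}, these balls contribute at most
\[
Cr_1^{-3}\int_0^\infty a^{-2}\min(1,a^2r_1^{-5})\,da\lesssim r_1^{-11/2}=Z .
\]

(iii) Let $a>d/10$. Take a partition of unity $\chi_\infty+\sum_i\chi_i=1$ in which $\chi_\infty$ is supported in $|x|\ge r_1/2$. The $O(L)$ functions $\chi_i$ are supported in balls $b_i=B(z_i,d_i/10)$ with $|z_i|\le r_1$, $d_i=d(z_i)$, and $|\nabla\chi_i|\lesssim1/d_i$. Then
\[
\sigma_b^2\lesssim\Tr f_b^2\chi_\infty^2\bar\gamma+L\sum_i\wick{f_b\chi_i}^2 .
\]
The balls of this class that meet $b_i$ have $a\gtrsim d_i$ and total measure $O(1/d_i)$. By \eqref{eq:area},
\begin{equation}\label{eq:large}
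\int_{a>d/10}\sigma_b^2\,d\mu\la r_1^{-4}+\sum_i\big(k(z_i)^2d_i+\cE_{b_i}/k(z_i)\big)\la Z+Z^{-4/11}\cE(\bar\gamma).
\end{equation}

(iv) Let $|z|\le r_1$ and $dL^{-4}<a\le d/10$. By \eqref{eq:area} and \eqref{eq:kint}, the integral of $\sigma_b^2$ obeys the same final bound as in \eqref{eq:large}.

(v) Let $|z|\le r_1$ and $a_*\le a\le dL^{-4}$. Here $a(1+ka)$ and $(1+ka)/k$ are $O(L^{-4})$. By \eqref{eq:area},
\[
\sigma_b\beta_b+\beta_b^2\lesssim L(k^3a^5\cE_b)^{1/2}+L^{-2}a\cE_b\lesssim L^4k^3a^4+L^{-2}a\cE_b .
\]
The integral of this is $O(L^CZ+L^{-1}\cE(\bar\gamma))$.

It remains to integrate the last term of \eqref{eq:small}. It is at most $\|\one_b\Pi_0\|^2\Tr\one_b\Pi_0$, and $\Tr\one_b\Pi_0\lesssim a^3k^2/d$. For $|z|\le Z^{-1/4}$, Lemma~\ref{lm:dos}(c) bounds it by $Ca^4k^2/d^2$, and \eqref{eq:kint} applies. For larger $|z|$ use $\|\one_b\Pi_0\|^2\lesssim\min(1,a^3k^2/d)$. This gives a contribution $O(\int_{|z|>Z^{-1/4}}|z|^{-20/3}dz)=O(Z^{11/12})$.
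\end{proof}

The next lemma says that each electron feels the mean field up to an error of order $(Z/|x|)^{1/2}$.

\begin{lm}\label{lm:R}
We have $\cE(\gamma)+\int|\Gamma_b|\,d\mu\la Z$. Moreover, with $m(x)=(1+Z/|x|)^{1/2}$,
\[
\|R(u)\|_\Psi+\|R(u)^*\|_\Psi+\|Ku\|\la\|mu\| .
\]
\end{lm}

\begin{proof}
The first claim follows from Lemmas~\ref{lm:sum} and~\ref{lm:corr}. We keep the notation of the last proof, with $\bar\gamma=\gamma$, and put $m_b^2=Z/(|z|+a)$. By \eqref{eq:rot}, $\cE_b\la Za^2/(|z|+a)^2$. It follows that
\begin{equation}\label{eq:point}
M_b\la a^2m_b^2\quad\text{if }am_b\le1,\qquad\sigma_b^2\la a^2m_b^2\quad\text{if }a\le d/10 .
\end{equation}
For $|z|>r_1$ both bounds come from \eqref{eq:rot} and \eqref{eq:q}. For $|z|\le r_1$ the first is \eqref{eq:Mb} with $p=m_b$. The second follows from the first if $|z|\le1/Z$, and from \eqref{eq:area} otherwise.

We next show that $\|W(x)\|_\Psi\la m(x)$. Write $W(x)=\int f_b(x)(n_b-\langle n_b\rangle)\,d\mu$. Balls with $a<a_*$ contribute a potential of range $2a_*$, whose norm is $O(1)$ because $\rho\le Z^C$. The others contribute at most
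\[
\int_{a\ge a_*}f_b(x)\big(\sigma_b+|\Gamma_b|^{1/2}\big)\,d\mu .
\]
For $\sigma_b$ use \eqref{eq:point} when $a\le d/10$, and Cauchy-Schwarz with \eqref{eq:large} otherwise. For $\Gamma_b$, rotation invariance bounds the integral of $|\Gamma_b|$ over the balls of radius about $a$ containing $x$ by $CL^CZ\min(1,a^2/|x|^2)$. Cauchy-Schwarz and a sum over dyadic $a$ finish this step.

Using $a(x)W(y)=(W(y)+|x-y|^{-1})a(x)$, one computes
\begin{multline*}
\langle\{R(u),R(u)^*\}\rangle=\int|u(x)|^2\|W(x)\|_\Psi^2\,dx-\iint\frac{\overline{u(x)}\gamma(x,y)u(y)}{|x-y|^2}\,dx\,dy\\
-2\operatorname{Re}\int\langle a^*(f_bu)R(f_bu)\rangle\,d\mu .
\end{multline*}
The double integral is non-negative, since $|x|^{-2}$ is positive definite. Let $\Theta$ be the supremum of the left side over $\|mu\|=1$. It is finite by Hardy's inequality and the bound on $W$. We have $\|a(f_bu)\|_\Psi\le\min(1,M_b^{1/2})\|f_bu\|$, and $m\ge\max(1,m_b)$ on $b$. So \eqref{eq:point} gives
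\[
|\langle a^*(f_bu)R(f_bu)\rangle|\la\Theta^{1/2}\min(1,a)\|f_bmu\|^2 .
\]
For $a<a_*$ the factor $\min(1,a)$ can be replaced by $Z^Ca^{3/2}$. Integrating, we obtain $\Theta\la1+\Theta^{1/2}$, hence $\Theta\la1$. The bound on $Ku$ now follows from \eqref{eq:anti}.
\end{proof}

\section{Comparison of two atoms}

From now on we assume that \eqref{eq:two} fails, and we put $\delta=L^{-B}$ and $g_*=g_{\ell_*}$. Then $\hat Z-Z=g_*+O(\delta Z^{1/3})$. Let $\alpha=Z/\hat Z$. A dilation by $\alpha$ turns $\alpha^2H_{\hat Z,\hat Z}$ into the Hamiltonian with nuclear charge $Z$ and electron repulsion $\alpha/|x-y|$. We mark quantities of this dilated atom by a hat. All previous estimates apply to it, with its own Fock operator
\[
\hat H=A+U-\alpha K_{\hat\gamma}+\alpha^2,\qquad U=(\alpha\hat\rho-\rho)*|x|^{-1}.
\]

\begin{lm}\label{lm:U}
$\|\nabla U\|_{L^2}^2+X(\alpha\hat\gamma-\gamma)\la Z$.
\end{lm}

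\begin{proof}
Put $D=\hat\gamma-\gamma$. Lemma~\ref{lm:R} for the second atom gives $\Tr\hat HD\le CZL^C$. Also $\Tr HD=\cE(\hat\gamma)-\cE(\gamma)$. Subtracting,
\[
\cE(\hat\gamma)+\int U(\hat\rho-\rho)-X(\alpha\hat\gamma-\gamma,D)\le CZL^C .
\]
Now $1-\alpha\lesssim Z^{-2/3}$, while $X(\hat\gamma)$ and the Coulomb energy of $\hat\rho$ are $O(Z^{7/3})$. Hence
\[
\int U(\hat\rho-\rho)\ge\frac1{4\pi}\|\nabla U\|^2-CZ^{1/2}\|\nabla U\|,\qquad X(\alpha\hat\gamma-\gamma,D)\le2X(D)+CZ .
\]
By Lemma~\ref{lm:corr}, $X(D)\le\cE(\hat\gamma)/16+CZL^C$. The claim follows.
\end{proof}

We now measure lengths in units of $h=Z^{-1/3}$ and energies in units of $Z^{4/3}$, without changing notation. Thus $A=-h^2\Delta-\Phi$, and the Coulomb kernel, also in $K_D$ and $X$, is $h^3/|x-y|$. By \eqref{eq:ivrii} and Lemma~\ref{lm:U},
\begin{equation}\label{eq:scaled}
\|\Phi-\Ptf\|_\cH\lesssim h,\qquad\|U\|_\cH\la h^2,\qquad X(\alpha\hat\gamma-\gamma)\la h .
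\end{equation}
The excitation energies are $\la h$. For both atoms $q\lesssim1+(hr)^{-3}$, so the mean-field potentials are $O(r^{-4}+h^3/r)$.

We describe both atoms with the same operator $A$. For the second atom we therefore include $a(Uu)$ in $R(u)$. Then \eqref{eq:comm} holds for both, \eqref{eq:gs} holds with $Ch^4$ in place of $C$, and
\begin{gather}
\langle\{R(u),a^*(u')\}\rangle=\langle u,\Sigma u'\rangle,\label{eq:Sigma}\\
\|R(u)\|_\Psi+\|R(u)^*\|_\Psi+\|\Sigma u\|\la h^2\|(1+|x|^{-1})^{1/2}u\| .\label{eq:Rs}
\end{gather}
Here $\Sigma=-K$ for the first atom. For the second it is $\hat\Sigma=\Sigma+U-K_{\alpha\hat\gamma-\gamma}$.

\section{Angular momentum channels}

By rotation invariance, $\gamma$ is the direct sum of $g_\ell$ copies of operators $\gamma_\ell$ on $L^2(\mathbb R_+)$. In channel $\ell$, the operator $A$ acts as
\[
A_\ell=-h^2\frac{d^2}{dr^2}-V,\qquad V=\Phi-\frac{h^2\ell(\ell+1)}{r^2}.
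\]
We write $\lambda=h(\ell+\frac12)$ and $\lambda_0=h^{2/9}$. Let $\Lambda=L^{B_1}$ with $B_1\ge1$, and $I=[1/\Lambda,\Lambda]$. The symbol $\lesssim_\Lambda$ denotes an inequality up to a factor $C\Lambda^C$, with $C$ independent of $B_1$. The results of this section hold for both atoms.

By \eqref{eq:scaled} and the convexity of $\Phi$, for $r\lesssim1/\lambda_0$,
\begin{equation}\label{eq:close}
\frac{|\Phi-\Ptf|}{\Ptf}+\Big(\frac{r|(\Phi-\Ptf)'|}{\Ptf}\Big)^2\lesssim h(1+r)^{7/2}\lesssim h^{2/9},
\end{equation}
and $\int_r^{2r}|\Phi''|\lesssim\Ptf(r)/r$. Hardy's inequality and $\Phi\le1/r$ show that a normalized $\phi$ in the range of $\one(A_\ell\le\epsilon)$, $\epsilon\ge0$, satisfies
\begin{equation}\label{eq:form}
h^2\|\phi'\|^2+\|r^{-1/2}\phi\|^2\lesssim\lambda^{-2}+\epsilon,\qquad\sup|\phi|^2\lesssim(\lambda^{-1}+\sqrt\epsilon)/h .
\end{equation}

For $\lambda_0\le\lambda\le2\lambda_c$ put $\varrho=C_0\max(\Lambda,1/\lambda)$. We take $C_0$ so large that both mean-field potentials are at most $\lambda^2/(8r^2)$ for $\varrho/10\le r\le10h^{-4/5}$. Let $A_\ell^D$ be the restriction of $A_\ell$ to $(0,4\varrho)$ with a Dirichlet condition, and let $\eta=c\lambda^2/\varrho^2$ with $c$ small.

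\begin{lm}\label{lm:ode}
\textup{(a)} If $\lambda\le c/\Lambda$ and $\epsilon\le1$, then
\[
\Tr\one_I\one(|A_\ell|\le\epsilon)\lesssim_\Lambda\epsilon/h+\max(\lambda,\lambda_0)^3 .
\]
\textup{(b)} If $\lambda_0\le\lambda\le2\lambda_c$, distinct eigenvalues of $A_\ell^D$ in $[-\eta,\eta]$ differ by at least $ch\lambda^3$.
\end{lm}

\begin{proof}
Put $\bar\lambda=\max(\lambda,\lambda_0)$. Suppose $(A_\ell-E)\phi=\zeta$ on a subinterval of $[1/\Lambda,c/\bar\lambda]$ on which $p^2=V+E\asymp\Ptf$. The Liouville-Green invariant
\[
J=p|\phi|^2+p^{-1}\big|h\phi'+hp'\phi/(2p)\big|^2\asymp p|\phi|^2+h^2|\phi'|^2/p
\]
satisfies
\[
|J'|\lesssim h\big(|V''|p^{-3}+V'^2p^{-5}\big)J+h^{-1}|\zeta|(J/p)^{1/2}.
\]
The coefficient of $J$ has integral $O(h\Lambda+h/\bar\lambda)$. So for any two points $r,s$ of the subinterval,
\begin{equation}\label{eq:LG}
J(r)\lesssim J(s)+h^{-1}\|\zeta\|\Big(\int J/p\Big)^{1/2}.
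\end{equation}

For (a), take $E=0$ and a normalized $\phi$ with $\|A_\ell\phi\|\le\epsilon$. Use the interval $[1/\Lambda,r_2]$, where $r_2=c/\bar\lambda$ if $\epsilon\le h$ and $r_2=2\Lambda$ otherwise. In the first case $V\gtrsim\bar\lambda^4\ge h$ there. In both cases an integration by parts gives $\int J/p\lesssim_\Lambda1$. The mean of $J$ over $[r_2/2,r_2]$ is then $\lesssim_\Lambda r_2^{-3}$. Now \eqref{eq:LG} gives $\sup_I|\phi|^2\lesssim_\Lambda\epsilon/h+\bar\lambda^3$, which implies (a).

For (b), put $r=e^t$ and $\phi=r^{1/2}y$. Then $\|\phi\|^2=\int y^2r^2dt$, and the eigenvalue equation becomes
\[
h^2\ddot y+Gy=0,\qquad G=r^2\Phi+Er^2-\lambda^2 .
\]
Let $E_1<E_2\le E_1+h$ be consecutive eigenvalues in $[-\eta,\eta]$, and let $E\in[E_1,E_2]$. Then $|E|r^2$ is a small multiple of $\lambda^2$. Let $t_0$ be the maximum point of $\Ftf+E_1r^2$, which is close to $t_c$, and put $p_0^2=h+G(t_0)_+$ with $G$ taken at $E_1$. Since $G$ is positive somewhere, $G(t_0)\ge-Ch$. Hence $|G-p_0^2|\lesssim h+|t-t_0|^2$ near $t_0$. By \eqref{eq:F} and \eqref{eq:close},
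\begin{equation}\label{eq:mono}
-\operatorname{sgn}(t-t_0)\,\dot G\gtrsim\Ftf\min(1,|t-t_0|)
\end{equation}
wherever $\Ftf\ge\lambda^2/2$ and $|t-t_0|\ge Ch^{1/2}$.

Let $y$ be a real solution on one side of $t_0$ that satisfies the boundary condition at that end. Put $S_0=h^2\dot y(t_0)^2+p_0^2y(t_0)^2$. We claim that, on this side,
\begin{equation}\label{eq:obs}
\int y^2r^2dt\lesssim\lambda^{-3}S_0/p_0 .
\end{equation}
For $|t-t_0|\lesssim h^{1/2}$, Gronwall's inequality gives $h^2\dot y^2+p_0^2y^2\lesssim S_0$. Further out, $S=h^2\dot y^2+Gy^2$ has $\dot S=\dot Gy^2$, so by \eqref{eq:mono} it decreases away from $t_0$. Thus $y^2\lesssim S_0/p_0^2$ for $|t-t_0|\le cp_0$.

Where $\Ftf\le3\lambda^2/5$, the solution decays towards the endpoint at a rate $\gtrsim\lambda/h$. The region $\Ftf<\lambda^2/2$ is therefore negligible in comparison with the region preceding it. At the endpoint $S\ge0$. So for any $t_1$ with $|t_1-t_0|\ge Ch^{1/2}$ and $\Ftf(t_1)\ge3\lambda^2/5$,
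\begin{equation}\label{eq:sonin}
\int_{\text{beyond }t_1}\Ftf\min(1,|t-t_0|)\,y^2dt\lesssim S(t_1).
\end{equation}
This proves \eqref{eq:obs} on the left side, and on the right side if $\lambda\gtrsim1$. For small $\lambda$, \eqref{eq:LG} gives $\phi^2\lesssim r^2S_0$ up to $r=c/\lambda$, and $S\lesssim\lambda S_0$ at that point. From there on we use \eqref{eq:sonin} and the fact that $r^2\lesssim\lambda^{-4}\Ftf$ where $\Ftf\ge\lambda^2/2$. This proves \eqref{eq:obs}.

The Pr\"ufer angle $\arctan(p_0y/h\dot y)$ at $t_0$ has $E$-derivative $\pm p_0(hS_0)^{-1}\int y^2r^2dt$, which is $O(h^{-1}\lambda^{-3})$. The difference of the left and right angles changes by $\pi$ between $E_1$ and $E_2$. This gives (b).
\end{proof}

For $\lambda_0\le\lambda\le2\lambda_c$, Lemma~\ref{lm:ode}(b) lets us choose $w\asymp h\lambda^3$ so that $A_\ell^D$ has at most one eigenvalue in $[-2w,2w]$, and none with modulus in $[w/2,2w]$. Let $e$ be the corresponding real normalized eigenfunction, or $e=0$ if there is none. For $\lambda<\lambda_0$ put $w=h\lambda_0^3$. In either case define
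\[
\Pi_0=\one(|A_\ell|\le w),\qquad\Pi_\pm=\one(\pm A_\ell>w).
\]

Suppose $\lambda\ge\lambda_0$, and let $\chi$ be a cutoff equal to one on $(0,2\varrho)$ and supported in $(0,3\varrho)$. Each application of Lemma~\ref{lm:agmon} in the barrier $[\varrho,4\varrho]$ gains a factor $h/\lambda$. Hence states of $A_\ell$ or $A_\ell^D$ with energy below $\eta$ are $O(h^\infty)$ on the support of $\chi'$, together with their derivatives. So $\chi$ intertwines the two operators below energy $\eta$, up to $O(h^\infty)$ in Hilbert-Schmidt norm. The same lemma gives $(1-\chi)\Pi_-=O(h^\infty)$, because $-V\ge-w/2$ for $r\ge\varrho$.

We shall no longer display errors $O(h^\infty)$. With this convention, the eigenfunctions of $A_\ell^D$ below $\eta$ may be cut off by $\chi$ and regarded as orthonormal eigenfunctions of $A_\ell$. Those below $-w$ span the range of $\Pi_-$, and
\begin{equation}\label{eq:count}
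\chi\Pi_0=|e\rangle\langle e|,\qquad\Tr\chi^2\one(|A_\ell|\le\epsilon)\lesssim\frac\epsilon{h\lambda^3}\quad(w\le\epsilon\le\eta/2).
\end{equation}
Put $p_\ell=\langle e,\gamma_\ell e\rangle$. This is the filling fraction of the subshell at the Fermi level.

\begin{lm}\label{lm:occ}
\textup{(a)} If $\lambda\le2\lambda_c$ and $|u|\le\one_I$, then
\[
|\Tr u(\gamma_\ell-\Pi_--\Pi_0\gamma_\ell\Pi_0)|\lesssim_\Lambda h/\lambda .
\]
\textup{(b)} For $\lambda_0\le\lambda\le2\lambda_c$ there are numbers $o_\ell$ with
\[
\Tr\Pi_-(1-\gamma_\ell)+|\Tr\gamma_\ell-\Tr\Pi_--p_\ell|\le o_\ell,\qquad\sum g_\ell\lambda^3o_\ell\lesssim_\Lambda h^{-2/3}.
\]
\textup{(c)} $\sum_{\lambda>2\lambda_c}g_\ell\Tr\one_I\gamma_\ell\lesssim_\Lambda h$.
\end{lm}

\begin{proof}
Since $\Tr A_+\gamma\lesssim h^{-5}$, energies above $h^{-20}$ can be ignored. Split the rest of $\Pi_\pm$ into $O(L)$ dyadic pieces $\Pi^\pm_\epsilon=\one(\epsilon<\pm A_\ell\le2\epsilon)$. For normalized $\phi$ in the range of $\Pi_\epsilon^+$, the first inequality in \eqref{eq:gs}, with \eqref{eq:Rs} and \eqref{eq:form}, gives
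\[
\operatorname{Re}\langle A_\ell\phi,\gamma_\ell\phi\rangle\le CL^Ch^2(\lambda^{-1}+\sqrt\epsilon)\|\gamma_\ell^{1/2}\phi\| .
\]
Apply this to approximate top eigenvectors of $\Pi_\epsilon^+\gamma_\ell\Pi_\epsilon^+$, and treat $\Pi_\epsilon^-$ likewise with the second inequality in \eqref{eq:gs}. We get
\begin{equation}\label{eq:shell}
\|\gamma_\ell^{1/2}\Pi_\epsilon^+\|+\|(1-\gamma_\ell)^{1/2}\Pi_\epsilon^-\|\la h^2(\lambda^{-1}+\sqrt\epsilon)/\epsilon .
\end{equation}

For all $\epsilon\ge w$ we have
\[
\Tr\one_I\one(|A_\ell|\le\epsilon)\lesssim_\Lambda\min(\epsilon,\sqrt\epsilon)/h .
\]
For $\epsilon\ge1$ this is a local Sobolev bound. For $\epsilon\le1$ it follows from Lemma~\ref{lm:ode}(a) if $\lambda\le c/\Lambda$, and from \eqref{eq:count} and \eqref{eq:form} otherwise. Expand the operator in (a) into blocks. Estimate each block by \eqref{eq:shell} for its factor of larger $\epsilon$, and by this trace bound. Each block contributes $\lesssim_\Lambda h/\lambda$, which proves (a).

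For (b), combine the square of \eqref{eq:shell} with \eqref{eq:count} for $\epsilon\le\eta/4$ and with \eqref{eq:form} for larger $\epsilon$. Since $\lambda^4\ge h$,
\[
\Tr\Pi_-(1-\gamma_\ell)+\Tr\chi^2\Pi_+\gamma_\ell\Pi_+\lesssim_\Lambda h^2\lambda^{-8}+h^3\lambda^{-12}\lesssim h^2\lambda^{-8}.
\]
The sum of these bounds with weights $g_\ell\lambda^3$ is $\lesssim_\Lambda\lambda_0^{-3}=h^{-2/3}$. By \eqref{eq:count},
\[
\Tr\chi^2\gamma_\ell=\Tr\Pi_-\gamma_\ell+p_\ell+\Tr\chi^2\Pi_+\gamma_\ell\Pi_+ .
\]
It remains to count the electrons with $r>2\varrho$. At most $Ch^{-3/5}$ electrons in total have $r>h^{-4/5}$. For the others, fix a dyadic range of $\lambda$ and a dyadic annulus of radius $r$ between $\varrho$ and $h^{-4/5}$. Let $H$ be the atom's own Fock operator, and $\Pi=\one(H\le\tau)$ in these channels, with $\tau=c\lambda^2/r^2$. Two applications of Lemma~\ref{lm:agmon}, with \eqref{eq:K}, show that the squared norm of $\Pi$ restricted to the annulus is at most
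\[
C(h/\lambda)^4+C\tau^{-2}h^3r^{-5}\lesssim h^3\lambda^{-3}.
\]
The number of electrons with $H>\tau$ is $\la h/\tau$. So the annulus holds $\la\lambda^{-3}+h^{-3/5}\lambda^{-2}$ electrons from these channels. Multiplying by $\lambda^3$ and summing proves (b).

In the channels with $\lambda>2\lambda_c$, the kinetic energy is at least $4\lambda_c^2/r^2$. The mean-field potential and $K$ together are at most $2\lambda_c^2/r^2+Ch^3/r$, by \eqref{eq:close} and \eqref{eq:K}. The shift in $H$ is of order $h^4$, so $H\gtrsim r^{-2}$ in these channels. Now (c) follows from the bound on the excitation energy.
\end{proof}

\section{Screening by the closed subshells}

We now use the failure of \eqref{eq:two}. Let $g_\ell\delta_\ell$ be the sum of the two terms with index $\ell$ there, so that $\sum g_\ell\delta_\ell\le\delta/h$. Let $o_\ell$ serve for both atoms. Lemma~\ref{lm:occ}(b) gives, for $\lambda_0\le\lambda\le2\lambda_c$ and $\ell\ne\ell_*$,
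\begin{equation}\label{eq:closed}
|\hat p_\ell-p_\ell|+\operatorname{dist}(p_\ell,\{0,1\})\lesssim\delta_\ell+o_\ell .
\end{equation}
Since $g_*\asymp1/h$, it also gives
\begin{equation}\label{eq:special}
p_{\ell_*}+(1-\hat p_{\ell_*})\lesssim\delta+\Lambda^Ch^{1/3}.
\end{equation}
In particular the function $e$ in channel $\ell_*$ is not zero. We call it $e_*$.

Let $|u|\le\one_I$. By Lemma~\ref{lm:ode}(a), $\Tr\one_I\Pi_0\lesssim_\Lambda\max(\lambda,\lambda_0)^3$; for $\lambda\ge c/\Lambda$ this is trivial. The contribution of $\Pi_0$ from all channels with $\lambda<\lambda_0$ is thus $\lesssim_\Lambda h^{-2}\lambda_0^5=h^{-8/9}$. By Lemma~\ref{lm:occ} and \eqref{eq:closed}, any set $\mathcal S$ of channels not containing $\ell_*$ satisfies
\begin{equation}\label{eq:rough}
\sum_{\mathcal S}g_\ell|\Tr u(\hat\gamma_\ell-\gamma_\ell)|\lesssim_\Lambda\#\{\ell\in\mathcal S:\lambda\le2\lambda_c\}+\frac\delta h+h^{-8/9}.
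\end{equation}
Similarly, by \eqref{eq:special},
\begin{equation}\label{eq:source}
g_*\big|\Tr u(\hat\gamma_{\ell_*}-\gamma_{\ell_*})-\langle e_*,ue_*\rangle\big|\lesssim_\Lambda\frac\delta h+h^{-2/3}.
\end{equation}
It follows that $\int_{|x|\in I}|\hat\rho-\rho|\lesssim_\Lambda1/h$. Poisson's equation $-\Delta U=4\pi h^3(\alpha\hat\rho-\rho)$ and \eqref{eq:scaled} then give
\begin{equation}\label{eq:BV}
\|U'\|_{BV(I)}\lesssim_\Lambda h^2 .
\end{equation}
This holds for every fixed $B_1$. We can now identify $U$.

\begin{lm}\label{lm:resp}
Let $\theta=L^{-B_2}$ with $B_2\ge1$. If $u$ is real and supported in $I$, and $\|u\|_{C^3}\le\Lambda$, then
\begin{multline*}
\Big|\cD(u,U)-h^3g_*\Big(\langle e_*,ue_*\rangle-\int u\rtf dx\Big)\Big|\\
\lesssim h^2\Big(\Lambda^C\theta+(\Lambda/\theta)^C(\delta^{1/2}+h^{1/6})\Big),
\end{multline*}
with $C$ independent of $B,B_1,B_2$.
\end{lm}

\begin{proof}
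Call $\ell\ne\ell_*$ regular if $\theta\le\lambda\le\lambda_c-\theta$. In Steps 1--3 we consider only regular channels, and implied constants may contain factors $(\Lambda/\theta)^C$.

Let $Q=\Pi_-$ if $p_\ell\le1/2$, and $Q=\Pi_-+|e\rangle\langle e|$ otherwise. Denote its eigenfunctions by $e_j$ and their energies by $E_j\le w$. On the range of $Q^\perp=1-Q$ we have $A_\ell\ge-w$. By \eqref{eq:form}, $\Tr Q\lesssim1/h$ and $Q(r,r)\lesssim1/h$. By Lemma~\ref{lm:occ}(b) and \eqref{eq:closed}, both atoms satisfy
\begin{equation}\label{eq:x}
\Tr Q(1-\gamma_\ell)+\Tr Q^\perp\gamma_\ell\le x_\ell,\qquad\text{where}\quad h\sum g_\ell x_\ell\lesssim\delta+h^{1/3}.
\end{equation}

\emph{Step 1: A commutator representation of $u$.} Fix $\lambda'\in[h\ell,h(\ell+1)]$ and write $\bar u=\bar u_{\lambda'}$. Between the turning points of $V_{\lambda'}$ define
\[
\xi(r)=\tfrac12V_{\lambda'}(r)^{-1/2}\int_{r_-}^r(u-\bar u)V_{\lambda'}^{-1/2}ds .
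\]
Then $2\xi'V_{\lambda'}+\xi V_{\lambda'}'=u-\bar u$. The integral vanishes at $r_+$ as well as at $r_-$. Near each turning point we can use $V_{\lambda'}$ as a coordinate, and see that $\xi$ extends to a $C^3$ solution of this equation. By \eqref{eq:F} it extends to an interval $I'$ reaching a distance $(\theta/\Lambda)^C$ beyond the turning points. We cut it off outside $I'$, so that $\|\xi\|_{C^3}\lesssim1$ and $r\asymp1$ on its support. By Lemma~\ref{lm:agmon}, the $e_j$ are $O(h^\infty)$ outside $I'$.

With $\cG=\xi\frac d{dr}+\frac12\xi'$, a direct computation gives
\begin{equation}\label{eq:transport}
u=\bar u+[A_\ell,\cG]-\{\xi',A_\ell\}+\zeta,
\end{equation}
where $\zeta=u-\bar u-2\xi'V-\xi V'-\frac12h^2\xi'''$. By \eqref{eq:scaled}, $\|\zeta\|_{L^2(I')}\lesssim h$. Hence $\|\zeta Q\|_2\lesssim h^{1/2}$.

For $E_j\le-2w$ and any operator $Y$ we have $(A_\ell-E_j)Q^\perp Ye_j=Q^\perp[A_\ell,Y]e_j$, and therefore
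\begin{equation}\label{eq:syl}
|E_j|\,\|Q^\perp Ye_j\|\le2\|[A_\ell,Y]e_j\| .
\end{equation}
Since $\|[A_\ell,\xi']e_j\|\lesssim h$ and $w\lesssim h$, it follows that
\[
\|Q^\perp\{\xi',A_\ell\}e_j\|\le\|[A_\ell,\xi']e_j\|+2|E_j|\,\|Q^\perp\xi'e_j\|\lesssim h
\]
for all $j$. Thus $\|Q^\perp\{\xi',A_\ell\}Q\|_2\lesssim h^{1/2}$.

\emph{Step 2: Stationarity.} Put $y_j=Q^\perp\cG e_j$. By \eqref{eq:x}, the diagonal blocks of $\gamma_\ell-Q$ have trace norm at most $x_\ell$, and $\|Q^\perp\gamma_\ell Q\|_2^2\le x_\ell$. Step 1 therefore gives
\[
\Tr u(\gamma_\ell-Q)=2\operatorname{Re}\sum_j\langle e_j,\gamma_\ell(A_\ell-E_j)y_j\rangle+O\big(x_\ell+(hx_\ell)^{1/2}\big).
\]
The expectation of $[a^*(y_j)a(e_j),\HH]$ vanishes in a ground state. By \eqref{eq:comm} and \eqref{eq:Sigma} this means
\[
\langle e_j,\gamma_\ell(A_\ell-E_j)y_j\rangle=-\langle e_j,\Sigma y_j\rangle+\langle a^*(y_j)R(e_j)\rangle+\langle a(e_j)R(y_j)^*\rangle .
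\]
We have $\|\cG Q\|\lesssim1/h$. By \eqref{eq:Rs} and \eqref{eq:x}, the last two terms sum to at most $Ch^2h^{-1}(x_\ell\Tr Q)^{1/2}\lesssim(hx_\ell)^{1/2}$. Hence
\[
\Tr u(\gamma_\ell-Q)=-\Tr\Sigma[\cG,Q]+O\big(x_\ell+(hx_\ell)^{1/2}\big),
\]
with the trace taken in one channel. The same holds for the second atom, with the same $Q$ and $\cG$. Subtracting,
\begin{equation}\label{eq:diff}
\Tr u(\hat\gamma_\ell-\gamma_\ell)=\Tr\xi U'Q+\Tr K_{\alpha\hat\gamma-\gamma}[\cG,Q]+O\big(x_\ell+(hx_\ell)^{1/2}\big).
\end{equation}

\emph{Step 3: Summation.} Integrate \eqref{eq:diff} over $\lambda'\in[h\ell,h(\ell+1)]$ against $4h^{-2}\lambda'd\lambda'$, a measure of total mass $g_\ell$. Then sum over the regular channels. By \eqref{eq:x} and Cauchy-Schwarz, the errors add up to $O(h^{-1}(\delta^{1/2}+h^{1/6}))$.

The exchange terms add up to $X(\alpha\hat\gamma-\gamma,Y)$, where $Y$ acts in each regular channel as the mean of $[\cG,Q]$ over $\lambda'$. By \eqref{eq:syl}, $\|y_j\|\lesssim\min(h^{-1},|E_j|^{-1})$. There are $O(1+\epsilon/h)$ levels with $|E_j|\le\epsilon$, so $\sum_j\|y_j\|^2\lesssim h^{-2}$. As $\sum g_\ell\lesssim h^{-2}$, we get $\|Y\|_2\lesssim h^{-2}$. Each derivative of an $e_j$ costs a factor $1/h$, so $\|\nabla Y\|_2\lesssim h^{-7/2}$. Hardy's inequality gives
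\[
X(Y)\lesssim h^3\|Y\|_2\|\nabla Y\|_2\lesssim h^{-5/2}.
\]
By \eqref{eq:scaled}, the exchange terms are $O(h^{-3/4})$.

For the main term we use Weyl's law. Let $I''$ be an interval in the convex hull of the support of $\xi$, and let $|s|\le h^{1/3}$. Dirichlet-Neumann bracketing on the scale $h^{1/2}$ shows that the sum of the negative eigenvalues of $A_\ell^D+s\one_{I''}$ equals its semiclassical value up to $O(h^{-1/2})$. The projection $Q$ minimizes $\Tr A_\ell^DQ$ up to $O(w)$. The variational principle with $s=\pm h^{1/3}$ thus gives
\[
\Tr\one_{I''}Q=\frac1{\pi h}\int_{I''}(V_{\lambda'})_+^{1/2}dr+O(h^{-5/6}).
\]
By \eqref{eq:BV}, applied with a larger $B_1$, the function $\xi U'$ has total variation $O(h^2)$. Using $(\xi V_{\lambda'}^{1/2})'=\frac12(u-\bar u)V_{\lambda'}^{-1/2}$ and integrating by parts, we find
\[
\Tr\xi U'Q=-\frac1{2\pi h}\int_{r_-}^{r_+}(u-\bar u)(U-\bar U_{\lambda'})V_{\lambda'}^{-1/2}dr+O(h^{7/6}).
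\]
So the main terms add up to $-h^{-3}\cJ(u,U)+O(h^{-5/6})$, except that the $\lambda$-integral in $\cJ$ is restricted to the regular channels.

\emph{Step 4: The other channels.} We have $\int_{I\cap(r_-,r_+)}V_\lambda^{-1/2}\lesssim_\Lambda1$, and $|U|\la h^2/\lambda$ for $r\ge r_-\gtrsim\lambda^2$. The omitted part of $\cJ(u,U)$ is therefore $\lesssim_\Lambda\theta h^2$.

There are $O(\theta/h)$ channels with $\lambda<\theta$ or $|\lambda-\lambda_c|\le\theta$. To these, and to those with $\lambda>2\lambda_c$, we apply \eqref{eq:rough}. For $\lambda_c+\theta<\lambda\le2\lambda_c$ we have $\Pi_-=0$ and $e=0$, so $\Tr\gamma_\ell,\Tr\hat\gamma_\ell\le o_\ell$. The channel $\ell_*$ is covered by \eqref{eq:source}. Altogether,
\[
h^3\int u(\hat\rho-\rho)\,dx=h^3g_*\langle e_*,ue_*\rangle-\cJ(u,U)
\]
up to the error in the lemma. Finally, Poisson's equation gives
\[
\int u'U'r^2dr=\alpha h^3\int u(\hat\rho-\rho)\,dx-(1-\alpha)h^3\int u\rho\,dx .
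\]
Here $1-\alpha=h^3g_*(1+O(\delta))$, and $h^3\rho-\rtf=O(h)$ in the dual of $\cH$. This proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:two}]
We first show that the level of $e_*$ rises. Its classically allowed region lies within $O(c_0^{1/2})$ of $r_c$. Fix $c_0$ so small that, by Lemma~\ref{lm:agmon}, $e_*^2dr$ agrees up to $O(h^\infty)$ with a measure $\nu$ as in Lemma~\ref{lm:max}. We choose the parameters in the following order, each as a power of $L$.
\begin{itemize}
\item $R_0$ is so large that $\sup_{r\ge R_0}|U|=o(h^2)$.
\item $\tau$ is so small that $u,v$ in Lemma~\ref{lm:max}(c) satisfy $\|u-v\|_\cH(h^2+\|U\|_\cH)=o(h^2)$.
\item $\Lambda$ is so large that Lemma~\ref{lm:resp} applies to $u$.
\item $\theta$, and then $\delta$, are so small that the error in Lemma~\ref{lm:resp} is $o(h^2)$.
\end{itemize}
The first two choices are possible by \eqref{eq:scaled}. Since $h^3g_*\asymp h^2$, Lemmas~\ref{lm:max} and~\ref{lm:resp} give
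\begin{equation}\label{eq:rise}
\langle e_*,Ue_*\rangle=\cD(u,U)+o(h^2)\ge c_1h^3g_*+o(h^2)\ge ch^2 .
\end{equation}

Let $E$ be the eigenvalue of $A$ belonging to $e_*$. Define the orbital energies
\[
\epsilon=E+\langle e_*,\Sigma e_*\rangle,\qquad\hat\epsilon=E+\langle e_*,\hat\Sigma e_*\rangle .
\]
Let $P_*$ be the projection onto the $g_*$ states with radial part $e_*$. The bound \eqref{eq:K} applies with $P_*$ in place of $\gamma$ and gives $X(P_*)\lesssim h^3g_*^{3/2}\lesssim h^{3/2}$. Hence
\[
|\langle e_*,K_{\alpha\hat\gamma-\gamma}e_*\rangle|=g_*^{-1}|X(\alpha\hat\gamma-\gamma,P_*)|\la h^{9/4},
\]
and \eqref{eq:rise} yields $\hat\epsilon-\epsilon\ge ch^2/2$.

On the other hand, by \eqref{eq:Sigma}, each orbital energy is the sum of the two expectations in \eqref{eq:gs} for $u=e_*$. Write $p=p_{\ell_*}$ and $\hat p=\hat p_{\ell_*}$. For the first atom we use the second inequality in \eqref{eq:gs}, and for the second atom the first. Estimating the other expectation by \eqref{eq:Rs}, we get
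\[
\epsilon\ge pE-CL^Ch^2p^{1/2}-Ch^4,\qquad\hat\epsilon\le(1-\hat p)E+CL^Ch^2(1-\hat p)^{1/2}.
\]
By \eqref{eq:Rs}, $|\epsilon-E|+|\hat\epsilon-E|\la h^2$. If $B$ is large enough, \eqref{eq:special} now shows that $\epsilon\ge-o(h^2)$ and $\hat\epsilon\le o(h^2)$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $B_0$ be the exponent in Theorem~\ref{thm:two}, and put $\beta=(\log X)^{-B_0-1}$. Call $Z\in[X,2X]$ good if $\sum_\ell|N_\ell(Z)-N_\ell^{\rm rule}(Z)|<\beta X^{1/3}$, and bad otherwise. It suffices to find $c\beta X$ bad integers.

Let $\mathcal S$ be the set of $\ell$ with $|\ell X^{-1/3}-\lambda_c|\le c_0/2$. Fix $c>0$ so small that, for $X\le Z\le(1+3c)X$, all $\ell\in\mathcal S$ satisfy $|\ell Z^{-1/3}-\lambda_c|\le c_0$, and $\max\mathcal S>\lambda_cZ^{1/3}$. We may assume that there are good integers $Z'\in[X,(1+c)X]$ and $Z''\in[(1+2c)X,(1+3c)X]$, as otherwise we are done.

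By \eqref{eq:fermi}, $\sum_{\ell\in\mathcal S}N_\ell$ increases by $\gtrsim X$ from $Z'$ to $Z''$. The same is then true of $\sum_{\ell\in\mathcal S}N_\ell^{\rm rule}$. So there are $\gtrsim X^{2/3}$ indices $i$ with $\ell_i\in\mathcal S$ and $[Z_{i-1},Z_i]\subset[Z',Z'']$.

For each such $i$, one of the intervals $[Z_{i-1},Z_{i-1}+\beta X^{1/3}]$ and $[Z_i-\beta X^{1/3},Z_i]$ contains only bad integers. Indeed, a good $Z$ in the first and a good $\hat Z$ in the second would make the left side of \eqref{eq:two} at most $4\beta X^{1/3}$, with $\ell_*=\ell_i$ and $n_\ell=\#\{j<i:\ell_j=\ell\}$. Theorem~\ref{thm:two} forbids this. We have thus found $\gtrsim\beta X$ bad integers, and the theorem holds with $B=B_0+2$.
\end{proof}

\end{document}
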